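\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\Nuc{\mathcal N}
\def\PP{\mathcal P}
\def\QQ{\mathcal Q}
\newcommand{\pa}{\par\vspace{0.2cm}\noindent}

\title{On Day's problem for groups of type $F_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A group is of type $F_n$ if it has a classifying space with finite
$n$-skeleton. We show that for every $n$ there is an amenable group of type
$F_n$ which is not elementary amenable. The case $n=2$ is a theorem of
Grigorchuk. More generally, every contracting self-similar group $\Gamma$
embeds in a group of type $F_n$ which is amenable whenever $\Gamma$ is. The
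larger group is an ascending HNN extension of a wreath product of $\Gamma$
with a Houghton group. In the second part of the paper we use the same
contraction to prove that the R\"over--Nekrashevych group of every
contracting group is of type $F_\infty$.

\vspace{0.1cm}\noindent {\bf Keywords:} Amenable group, finiteness
properties, contracting group, Grigorchuk group, ascending HNN extension,
R\"over--Nekrashevych group.

\vspace{0.1cm}\noindent {\bf MSC Subject:} 20 F 65, 20 E 08, 43 A 07, 57 M 07.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Day (\cite{Day}) considered the smallest class of groups which contains the
finite and the abelian groups and is closed under subgroups, quotients,
extensions and directed unions. Its members are called {\em elementary
amenable}, and Day's problem asks whether they are the only amenable groups.
The first counterexamples were Grigorchuk's groups of intermediate growth
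(\cite{Gr1}), which are finitely generated but not finitely presented.
Grigorchuk later solved the problem for finitely presented groups by
embedding the first of these groups in a finitely presented ascending HNN
extension (\cite{Gr2}).

\pa
This construction was extended by Bartholdi (\cite{Bar}) to groups with
ascending endomorphic presentations. Bartholdi and Vir\'ag (\cite{BV})
obtained from the Basilica group a finitely presented amenable group which is
not even {\em subexponentially amenable}, meaning that Day's operations do
not produce it from groups of subexponential growth. A recent preprint
(\cite{OA1}) constructs an infinite finitely presented simple amenable group.

\pa
Finite generation and finite presentability are the first two of the
finiteness conditions $F_n$, and Day's problem can be posed under each of
them. The higher conditions are restrictive in this setting. For instance,
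Kropholler (\cite{Kr}) proved that in an elementary amenable group of type
$F_\infty$ the finite subgroups have bounded order. General embedding
theorems do not settle the matter: every finitely presented group embeds in
the group of type $F_\infty$ of \cite{OA2}, but that group contains
non-abelian free subgroups. To the best of our knowledge, Day's problem was
open for groups of type $F_n$ for every $n\geq 3$. We solve it for all
finite $n$.

\begin{theorem}\label{main1}
For every $n\geq 2$ there is an amenable group which is of type $F_n$, is not
of type $F_{n+1}$, and is not elementary amenable. It can be chosen to contain
the first Grigorchuk group. It can also be chosen not to be subexponentially
amenable.
\end{theorem}

\noindent
This follows from an embedding theorem for {\em contracting} self-similar
groups, whose definition is recalled in section 2. We write $S_k$ for the
symmetric group.

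\begin{theorem}\label{main2}
Let $\Gamma$ be a contracting self-similar group over an alphabet with $d$
letters, and let $n\geq2$. Then $\Gamma$ embeds in a group $G$ of type $F_n$
which fits into an exact sequence
\[ 1\to N\to G\to \Z[1/d]^n\rtimes\Z\to 1, \]
where every finitely generated subgroup of $N$ embeds in
$\Gamma^k\rtimes S_k$ for some $k$. In particular, if $\Gamma$ is amenable
then so is $G$.
\end{theorem}

\noindent
Our starting point is the method used by Funar and Otera (\cite{FO},
section 5), after Mihalik (\cite{Mi}) and Brick and Mihalik (\cite{BrM}), to
study the tameness of Grigorchuk's finitely presented group. They divide the
Cayley complex of an ascending HNN extension into horizontal leaves and
vertical tubes, and push loops upward along the tubes. When the base group is
infinitely presented the leaves are not simply connected. In their situation
the loops which remain in a leaf are then filled by going back {\em downward},
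since the endomorphism makes the relators longer.

\pa
We choose the extension so that the upward push does all the work. The
self-similarity of a contracting group shortens words, but it takes values in
$\Gamma^d\rtimes S_d$ and so is not an endomorphism of $\Gamma$. It does
induce an endomorphism of the wreath product of $\Gamma$ with a Houghton
group. In the associated HNN extension a sphere of any dimension, pushed far
enough upward, falls into a single cell of a leaf. No connectivity of the
leaves is needed, and so we can take them with finitely many orbits of cells
in each dimension.

\pa
The second part of the paper concerns the R\"over--Nekrashevych group
$V_d(\Gamma)$, in which the self-similarity is applied locally instead of
globally. R\"over (\cite{Ro}) proved that it is finitely presented when
$\Gamma$ is the Grigorchuk group, and Nekrashevych (\cite{N4}) proved this for
all contracting $\Gamma$. This led to the question whether all these groups
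are of type $F_\infty$. Positive answers were given for finite $\Gamma$ by
Farley and Hughes (\cite{FH}), for the Grigorchuk group by Belk and Matucci
(\cite{BeM}), and by Skipper and Zaremsky (\cite{SZ}) for a class containing
the \v Suni\'c groups and the self-similar groups of type $F_\infty$. We know
of no earlier answer in the general case. In section 5 we prove:

\begin{theorem}\label{main3}
If $\Gamma$ is a contracting self-similar group, then $V_d(\Gamma)$ is of type
$F_\infty$.
\end{theorem}

\noindent
The groups $V_d(\Gamma)$ are not amenable, and the group $G$ of Theorem
\ref{main2} depends on $n$. Thus we do not decide whether an amenable group of
type $F_\infty$ must be elementary amenable. Remark \ref{limit} explains the
limitation of our construction.

\section{Preliminaries on finiteness conditions and contracting groups}

\subsection{The conditions $F_n$}

\begin{definition}
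A space is {\em $n$-finite} if it is homotopy equivalent to a CW complex, not
necessarily connected, with finite $n$-skeleton. A group $W$ is of
{\em type $F_n$} if $K(W,1)$ is $n$-finite, and of {\em type $F_\infty$} if
this holds for all $n$.
\end{definition}

\noindent
Type $F_n$ passes to finite direct products and to retracts. It holds for a
group if and only if it holds for a subgroup of finite index. A general
reference is \cite{Ge}.

\pa
By a {\em $W$-complex} we mean a CW complex $Y$ whose closed cells are convex
polytopes, together with an action of $W$ which permutes the cells by affine
maps. We denote by $EW$ the universal covering of a $K(W,1)$ complex and set
$Y_W=(Y\times EW)/W$. Products of complexes carry the CW topology. The next
lemma is the usual argument behind Brown's criterion (\cite{Br}; see also
\cite{Ge}, sections 6.1 and 7.3).

\begin{lemma}\label{borel}
Let $n\geq2$. Suppose that the $W$-complex $Y$ has finitely many orbits of
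cells of dimension at most $n$, and that the stabilizers of these cells are of
type $F_n$. Then $Y_W$ is $n$-finite. If moreover $Y$ is $(n-1)$-connected,
then $W$ is of type $F_n$.
\end{lemma}

\begin{proof}
Filter $Y_W$ by means of the skeleta of $Y$. The orbit of a $j$-cell $e$, with
stabilizer $W_e$, contributes the space $(e\times EW)/W_e$, attached along
$(\partial e\times EW)/W_e$. This is a $j$-disk bundle over a $K(W_e,1)$,
attached along its sphere bundle. Up to homotopy equivalence we may replace
the base by any $K(W_e,1)$ complex. The attachment then adds one $(i+j)$-cell
for each $i$-cell of the base. For $j\leq n$ we choose a base with finite
$n$-skeleton. Altogether only finitely many cells of dimension at most $n$ are
added.

\pa
If $Y$ is $(n-1)$-connected, then $\pi_1(Y_W)=W$ and $\pi_i(Y_W)=0$ for
$2\leq i<n$. A $K(W,1)$ is obtained by attaching cells of dimension greater
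than $n$.
\end{proof}

\subsection{Houghton groups}
Let $T=\{1,\ldots,m\}\times\N$, where $0\in\N$. The {\em Houghton group} $H_m$
consists of the permutations $h$ of $T$ for which there are integers
$c_1,\ldots,c_m$ such that $h(i,j)=(i,j+c_i)$ for all large $j$. The map
$h\mapsto(c_1,\ldots,c_m)$ is a homomorphism onto the group $\Z^{m-1}$ of
integer vectors with sum zero. Its kernel is the group ${\rm FSym}(T)$ of
finitely supported permutations. In particular $H_m$ is amenable.

\begin{proposition}[\cite{Br}, section 5]\label{houghton}
For $m\geq3$ the group $H_m$ is of type $F_{m-1}$ and is not of type $F_m$.
\end{proposition}

\begin{remark}\label{stab}
The pointwise stabilizer in $H_m$ of a finite set $F\subset T$ is isomorphic
to $H_m$. To see this, renumber the points of each ray of $T\setminus F$ in
increasing order.
\end{remark}

\subsection{Contracting groups}
Let $A=\{0,\ldots,d-1\}$, with $d\geq2$. Let $A^*$ be the rooted tree of finite
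words over $A$, and $C=A^{\N}$ its boundary. The {\em section} of an
automorphism $g$ of $A^*$ at a word $u$ is the automorphism $g|_u$ defined by
\[ g(u\xi)=g(u)\,g|_u(\xi),\qquad \xi\in C. \]
We have $g|_{uv}=(g|_u)|_v$ and $(g\gamma)|_u=g|_{\gamma(u)}\,\gamma|_u$.

\begin{definition}
A group $\Gamma$ of automorphisms of $A^*$ is {\em self-similar} if it contains
all sections of its elements. It is {\em contracting} if, in addition, there
is a finite set $\Nuc\subset\Gamma$ such that for each $g\in\Gamma$ we have
$g|_u\in\Nuc$ for all sufficiently long words $u$.
\end{definition}

\noindent
We always take for $\Nuc$ the smallest such set, called the {\em nucleus}. It
contains $1$ and is closed under inverses and sections (\cite{N1}, section
2.11).

\begin{definition}
The {\em nucleus complex} $P$ is the simplicial complex with vertex set
$\Gamma$ whose simplices are the non-empty sets $S$ such that
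$g^{-1}g'\in\Nuc$ for all $g,g'\in S$.
\end{definition}

\noindent
The complex $P$ is locally finite and $\Gamma$ acts on it by left
translations. Rips complexes of this kind were used for contracting groups by
Nekrashevych in \cite{N3}. For $u\in A^*$ define
\[ s_u:\Gamma\to\Gamma,\qquad s_u(g)=g|_{g^{-1}(u)}. \]
The rules for sections give
\begin{equation}\label{sect}
s_u(1)=1,\qquad s_{uv}=s_v\circ s_u,\qquad
s_{g(u)}(g\gamma)=g|_u\,s_u(\gamma).
\end{equation}

\begin{lemma}\label{shrink}
Each $s_u$ extends to a simplicial map $P\to P$. For every finite subcomplex
$L\subset P$ there is $k$ such that, for each word $u$ of length $k$, the image
$s_u(L)$ is contained in one simplex of $P$.
\end{lemma}

\begin{proof}
By (\ref{sect}) we have $s_u(g)^{-1}s_u(g')=s_{g^{-1}(u)}(g^{-1}g')$, which is
a section of $g^{-1}g'$ at a word of the same length as $u$. The first claim
follows because $\Nuc$ is closed under sections. For the second, choose $k$
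such that all sections at depth $k$ of the finitely many elements $g^{-1}g'$,
with $g,g'$ vertices of $L$, belong to $\Nuc$.
\end{proof}

\section{Ascending HNN extensions with infinitely presented base}

\noindent
Let $\varphi$ be an injective endomorphism of a group $W$. The associated
ascending HNN extension is
\[ G=\langle W,t\;|\;twt^{-1}=\varphi(w),\; w\in W\rangle. \]
It contains $W$, and each of its elements can be written as $t^{-a}wt^b$ with
$a,b\geq0$ and $w\in W$. The following criterion applies the picture of leaves
and tubes from \cite{FO} in all dimensions.

\begin{proposition}\label{push}
Let $Y$ be a non-empty $W$-complex such that $Y_W$ is $n$-finite. Suppose that
there is a continuous map $f:Y\to Y$ with the following properties:
\begin{enumerate}
\item $f(wy)=\varphi(w)f(y)$ for all $w\in W$ and $y\in Y$;
\item for every finite subcomplex $K\subset Y$ there is $k$ such that
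$f^k|_K:K\to Y$ is homotopic to a constant map.
\end{enumerate}
Then $G$ is of type $F_n$.
\end{proposition}

\begin{proof}
Since $W$ acts freely on the contractible complex $EW$, there is a
$\varphi$-equivariant map $e:EW\to EW$. Put $\widehat Y=Y\times EW$ and
$\widehat f=f\times e$. Then $W$ acts freely on $\widehat Y$ with quotient
$Y_W$, and $\widehat f$ still satisfies (1) and (2).

\pa
Let $Z$ be the quotient of $G\times\widehat Y\times[0,1]$ by the relations
\[ (gw,y,r)\sim(g,wy,r),\qquad (g,y,1)\sim(gt^{-1},\widehat f(y),0). \]
These are compatible because $wt^{-1}=t^{-1}\varphi(w)$. For every coset $gW$
the space $Z$ contains a {\em leaf}, namely the copy of $\widehat Y$ formed by
the points $[g,y,0]$. It also contains a {\em tube}, which is a mapping
cylinder of $\widehat f$ going from the leaf $gW$ up to the leaf $gt^{-1}W$.
The group $G$ acts on $Z$ by covering transformations, and $Z/G$ is the mapping
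torus of the self-map of $Y_W$ induced by $\widehat f$.

\pa
This mapping torus is homotopy equivalent to that of a cellular self-map of a
complex with finite $n$-skeleton. Hence $Z/G$ is $n$-finite. It remains to show
that every map from a sphere $S^i$, $i\geq0$, to $Z$ is homotopic to a
constant.

\pa
Define the height of $[g,y,r]$ to be $r$ minus the exponent sum of $t$ in $g$.
This is a continuous function $\chi$ on $Z$. Increasing $r$ at unit speed, and
passing to the next tube when $r$ reaches $1$, defines a semi-flow $\Phi_s$ on
$Z$ with $\chi\circ\Phi_s=\chi+s$. If $g=t^{-a}wt^b$, then
\[ gt^{-j}W=t^{-(j+a-b)}W\qquad\text{for all } j\geq b. \]
Thus, for all large $\ell$, the flow carries the leaf $gW$ into the leaf
$t^{-\ell}W$, which has height $\ell$.

\pa
The image of a sphere is compact, so it meets only finitely many leaves and
open tubes. For large $\ell$ the homotopy
$z\mapsto\Phi_{s(\ell-\chi(z))}(z)$, $0\leq s\leq1$, therefore pushes the whole
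sphere into the leaf $t^{-\ell}W$. Flowing for a further time $k$ composes the
resulting map $S^i\to\widehat Y$ with $\widehat f^{\,k}$. By (2), for a suitable
$k$ this composition is null-homotopic in the leaf $t^{-\ell-k}W$. Hence $Z$ is
weakly contractible, and $Z/G$ is an $n$-finite $K(G,1)$.
\end{proof}

\begin{remark}
We did not assume that $W$ is finitely presented, nor that $Y$ is connected.
The homotopy of a leaf only has to die in the direct limit under $f$, and the
time it takes to die may depend on the sphere.
\end{remark}

\section{Proof of Theorem \ref{main2} and applications}

\subsection{Plan of the proof}
Fix a contracting group $\Gamma$ and $n\geq 2$. Set $m=n+1$ and
$T=\{1,\ldots,m\}\times\N$. We place a copy of the Cantor set $C$ at each point
of $T$, and let $W$ be the group which acts on finitely many copies through
$\Gamma$ and permutes the copies through $H_m$. Cutting every copy into $d$
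pieces and renumbering the pieces gives an endomorphism $\varphi$ of $W$.

\pa
As a leaf we take a restricted product of nucleus complexes, one for each point
of $T$. Its cells have Houghton groups as stabilizers, up to finite index, and
this gives the finiteness needed in Proposition \ref{push}. The null-homotopies
come from Lemma \ref{shrink}.

\subsection{The group $G$}
Let $W=\left(\bigoplus_T\Gamma\right)\rtimes H_m$. We regard it as the group of
bijections $w$ of $T\times C$ of the form
\begin{equation}\label{elem}
w(\tau,\xi)=(h\tau,\,g_\tau(\xi)),
\end{equation}
where $h\in H_m$, $g_\tau\in\Gamma$, and $g_\tau=1$ for all but finitely many
$\tau$.

\pa
For $\tau=(i,j)\in T$ and $x\in A$ put $\tau\cdot x=(i,dj+x)$. This defines a
bijection $T\times A\to T$. By iteration we define $\tau\cdot u$ for all words
$u$. Let $\theta$ be the bijection of $T\times C$ given by
\[ \theta(\tau,x\xi)=(\tau\cdot x,\,\xi). \]

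\begin{lemma}\label{endo}
The formula $\varphi(w)=\theta w\theta^{-1}$ defines an injective endomorphism
of $W$. It induces multiplication by $d$ on the quotient $\Z^n$ of translation
vectors.
\end{lemma}

\begin{proof}
For $w$ as in (\ref{elem}) we compute
\begin{equation}\label{phi}
\theta w\theta^{-1}(\tau\cdot x,\,\xi)
=\bigl((h\tau)\cdot g_\tau(x),\; g_\tau|_x(\xi)\bigr).
\end{equation}
The sections $g_\tau|_x$ belong to $\Gamma$, and almost all of them are
trivial. If $\tau=(i,j)$ with $j$ large, then $g_\tau=1$ and
$h\tau=(i,j+c_i)$. The permutation of $T$ in (\ref{phi}) then sends $(i,dj+x)$
to $(i,dj+x+dc_i)$. So it belongs to $H_m$ and has translation vector
$(dc_1,\ldots,dc_m)$. Injectivity is clear.
\end{proof}

\noindent
We define $G$ to be the ascending HNN extension of $W$ associated to
$\varphi$. It contains $W$, and hence $\Gamma$.

\begin{lemma}\label{exact}
The group $G$ fits into an exact sequence as in Theorem \ref{main2}.
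\end{lemma}

\begin{proof}
The kernel of $W\to\Z^n$ is
$W_0=\left(\bigoplus_T\Gamma\right)\rtimes{\rm FSym}(T)$, and
$\varphi(W_0)\subset W_0$ by Lemma \ref{endo}. Hence
$N=\bigcup_{j\geq0}t^{-j}W_0t^j$ is an increasing union. It is normalized by
$t$. It is also normalized by $W$, since $W\subset t^{-j}Wt^j$ for all
$j\geq 0$. So $N$ is the normal closure of $W_0$, and $G/N$ is the ascending
HNN extension of $\Z^n$ by multiplication by $d$. This group is
$\Z[1/d]^n\rtimes\Z$.

\pa
A finitely generated subgroup of $N$ is conjugate into $W_0$. The conjugate is
supported on $F\times C$ for some finite $F\subset T$, and so it embeds in
$\Gamma^k\rtimes S_k$ with $k=|F|$.
\end{proof}

\subsection{The leaf}
Let $Y$ be the set of families $p=(p_\tau)_{\tau\in T}$ of points of $P$ such
that $p_\tau$ is the vertex $1$ for all but finitely many $\tau$. We make it a
CW complex whose closed cells are the products $\prod_\tau S_\tau$, where each
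$S_\tau$ is a simplex of $P$ and almost all of them equal $\{1\}$. The element
$w$ of (\ref{elem}) acts by
\[ (wp)_{h\tau}=g_\tau\,p_\tau. \]
In this way $Y$ becomes a $W$-complex.

\begin{lemma}\label{cells}
The space $Y_W$ is $n$-finite.
\end{lemma}

\begin{proof}
Let $e=\prod_\tau S_\tau$ be a cell of dimension at most $n$. The set $F$ of
those $\tau$ with $\dim S_\tau>0$ has at most $n$ elements. After applying an
element of $\bigoplus_T\Gamma$ we may assume that $1\in S_\tau$ for all $\tau$.
Then $S_\tau=\{1\}$ for $\tau\notin F$ and $S_\tau\subset\Nuc$ for $\tau\in F$.
After applying a finitely supported permutation we may also assume that $F$
lies in a fixed subset of $T$ with $n$ elements. Since $\Nuc$ is finite, there
are finitely many orbits of such cells.

\pa
Keep $e$ in this position, and suppose that $w$ stabilizes it. Then $h(F)=F$
and $g_\tau S_\tau=S_{h\tau}$ for all $\tau$. In particular $g_\tau=1$ for
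$\tau\notin F$. The stabilizer $W_e$ acts on the finite set of pairs
$(\tau,\gamma)$, with $\tau\in F$ and $\gamma$ a vertex of $S_\tau$, by
$(\tau,\gamma)\mapsto(h\tau,g_\tau\gamma)$. An element acts trivially exactly
when $h$ fixes $F$ pointwise and all $g_\tau$ are trivial. By Remark
\ref{stab}, $W_e$ has a subgroup of finite index isomorphic to $H_{n+1}$. It is
of type $F_n$ by Proposition \ref{houghton}, and Lemma \ref{borel} applies.
\end{proof}

\begin{remark}
Finiteness conditions for permutational wreath products were studied in
\cite{Co,BCK,KM}, and the count of cells above follows the use of product
complexes in \cite{KM}. By \cite{Co}, the group $W$ is not finitely presented
unless $\Gamma$ is. So the stable letter is needed already for $n=2$.
\end{remark}

\subsection{The vertical map}
Define $f:Y\to Y$ by
\[ f(p)_{\tau\cdot x}=s_x(p_\tau),\qquad \tau\in T,\; x\in A. \]
Since $s_x(1)=1$, the family $f(p)$ belongs to $Y$. The map $f$ sends each
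closed cell continuously into a closed cell, and so it is continuous.

\begin{lemma}\label{vertical}
The map $f$ satisfies conditions (1) and (2) of Proposition \ref{push}.
\end{lemma}

\begin{proof}
The last identity in (\ref{sect}) holds for all points of $P$ in place of
$\gamma$, because both sides are simplicial maps which agree on vertices. For
$w$ as in (\ref{elem}) we obtain
\[ f(wp)_{(h\tau)\cdot g_\tau(x)}=s_{g_\tau(x)}(g_\tau p_\tau)
=g_\tau|_x\,s_x(p_\tau)=g_\tau|_x\,f(p)_{\tau\cdot x}. \]
By (\ref{phi}) the right hand side is the coordinate of $\varphi(w)f(p)$ at
$(h\tau)\cdot g_\tau(x)$. These points exhaust $T$, which proves (1).

\pa
Let $K\subset Y$ be a finite subcomplex. There are a finite set $F\subset T$
and a finite subcomplex $L\subset P$ such that every $p\in K$ has
$p_\tau\in L$ for $\tau\in F$, and $p_\tau=1$ otherwise. Choose $k$ for $L$ as
in Lemma \ref{shrink}. For each word $u$ of length $k$ let $\Sigma_u$ be a
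simplex containing $s_u(L)$. By (\ref{sect}),
\[ f^k(p)_{\tau\cdot u}=s_u(p_\tau). \]
Thus $f^k(K)$ lies in the closed cell of $Y$ whose factor at $\tau\cdot u$ is
$\Sigma_u$ for $\tau\in F$, and $\{1\}$ for $\tau\notin F$. This cell is
contractible, which proves (2).
\end{proof}

\noindent
{\em End of the proof of Theorem \ref{main2}.} Lemmas \ref{cells} and
\ref{vertical} and Proposition \ref{push} show that $G$ is of type $F_n$. The
exact sequence is given by Lemma \ref{exact}. If $\Gamma$ is amenable then so
are the groups $\Gamma^k\rtimes S_k$, and hence so is $N$. As $G/N$ is
metabelian, $G$ is amenable. \qed

\subsection{Some examples and the proof of Theorem \ref{main1}}
We write $G_n(\Gamma)$ for the group just constructed.

\subsubsection{The Grigorchuk group: not elementary amenable}
The first Grigorchuk group $\Gamma$ is contracting, with $d=2$ (\cite{N1}). It
is a finitely generated infinite torsion group of subexponential growth
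(\cite{Gr1}). Hence it is amenable, and by a theorem of Chou (\cite{Ch}) it is
not elementary amenable. So $G_n(\Gamma)$ is an amenable group of type $F_n$
which is not elementary amenable. Here $N$ is a torsion group, and thus
$G_n(\Gamma)$ is torsion-by-metabelian.

\subsubsection{The Basilica group: not subexponentially amenable}
The Basilica group $B$ is contracting and is not subexponentially amenable
(\cite{GZ}), but it is amenable (\cite{BV}). Subexponential amenability passes
to subgroups. So $G_n(B)$ is an amenable group of type $F_n$ which is not
subexponentially amenable.

\pa
{\em Proof of Theorem \ref{main1}.} Let $G$ be one of the two groups above.
Then $G\times H_{n+1}$ is amenable, is of type $F_n$, and contains the
Grigorchuk group or the Basilica group, respectively. It retracts onto
$H_{n+1}$, so it is not of type $F_{n+1}$ by Proposition \ref{houghton}. \qed

\subsubsection{Bounded automata}
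A group generated by the states of a finite bounded automaton is contracting
(\cite{N1}, section 3.9) and amenable (\cite{BKN}). Therefore every such group
embeds in an amenable group of type $F_n$, for every $n$. This applies, for
instance, to the Gupta--Sidki groups.

\subsubsection{Groups without free subgroups}
Contracting groups have no non-abelian free subgroups (\cite{N2}). This
property is preserved by extensions and directed unions. Hence every
contracting group embeds, for every $n$, in a group of type $F_n$ without
non-abelian free subgroups.

\begin{remark}\label{limit}
The group $G_n(\Gamma)$ contains all finite groups. If $\Gamma$ is elementary
amenable then so is $G_n(\Gamma)$, and by Kropholler's theorem (\cite{Kr}) it
is not of type $F_\infty$. So the groups constructed here cannot be shown to be
of type $F_\infty$ by an argument valid for all contracting $\Gamma$.
\end{remark}

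\section{Proof of Theorem \ref{main3}}

\subsection{Plan of the proof}
Let $\Gamma$ be contracting. A {\em chart} is an injective map $\alpha:C\to C$
for which there is a partition of $C$ into cones $u_iC$ such that
\[ \alpha(u_i\xi)=v_i\,g_i(\xi),\qquad v_i\in A^*,\; g_i\in\Gamma. \]
By self-similarity, compositions and inverses of maps which are locally of this
form are again locally of this form. The {\em R\"over--Nekrashevych group}
$V=V_d(\Gamma)$ is the group of bijective charts.

\pa
Following Brown (\cite{Br}), we let $V$ act on a poset of tilings of $C$,
filtered by the number of tiles. As in section 4, each tile carries a simplex
of its own copy of the nucleus complex, and pushing upward means subdividing
tiles. The contraction makes the poset directed. We then show that the
inclusions between high stages of the filtration are highly connected. This
step adapts the reduction to elementary expansions due to Stein (\cite{St}) and
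a connectivity argument of Belk and Forrest (\cite{BF}).

\pa
We identify a poset with its order complex and use three standard facts
(\cite{Q}, section 1, and \cite{Bj}).
\begin{enumerate}
\item[(P1)] A non-empty poset in which any two elements have an upper bound is
contractible.
\item[(P2)] An order-preserving self-map $r$ with $r(y)\geq y$ for all $y$ is
homotopic to the identity.
\item[(P3)] Let $h:\mathcal X\to\mathcal Y$ be order-preserving. If the fibers
$\{x\;;\;h(x)\leq y\}$ are $n$-connected for all $y\in\mathcal Y$, then $h$
induces a bijection on components and isomorphisms on $\pi_i$ for
$1\leq i\leq n$. If they are all contractible, then $h$ is a homotopy
equivalence.
\end{enumerate}

\subsection{Decorated tilings}
The group $V$ acts on charts on the left, and $\Gamma$ acts freely on them on
the right. A {\em tile} is an orbit $\tau=\alpha\Gamma$. Its {\em support} is
$\alpha(C)$. For a word $u$ let $\alpha_u$ be the chart
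$\xi\mapsto\alpha(u\xi)$. Then
\begin{equation}\label{child}
(\alpha g)_u=\alpha_{g(u)}\,g|_u,\qquad g\in\Gamma.
\end{equation}
The tiles $\alpha_u\Gamma$, $u\in A^*$, are the {\em descendants} of $\tau$.
They include $\tau$ itself, and those with $u$ of length one are its
{\em children}. Different words $u$ give different supports. By (\ref{child})
the rooted tree of descendants does not depend on the choice of
$\alpha\in\tau$.

\pa
If $\sigma$ is a descendant of $\tau$, then for each $\beta\in\tau$ there is a
unique $u$ with $\beta_u\in\sigma$. We put $\rho_\sigma(\beta)=\beta_u$. If
$\sigma'$ is a descendant of $\sigma$, then
$\rho_{\sigma'}(\rho_\sigma(\beta))=\rho_{\sigma'}(\beta)$.

\begin{definition}
A {\em cluster} in the tile $\tau$ is a non-empty set $S\subset\tau$ such that
$\beta\in\alpha\Nuc$ for all $\alpha,\beta\in S$.
\end{definition}

\noindent
Clusters are finite, and each chart belongs to finitely many of them. Formula
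(\ref{child}) gives the two assertions of Lemma \ref{shrink} in the following
form. The maps $\rho_\sigma$ send clusters to clusters. If $F\subset\tau$ is
any non-empty finite set, then $\rho_\sigma(F)$ is a cluster for all
sufficiently deep descendants $\sigma$ of $\tau$.

\begin{definition}
A {\em tiling} is a finite set $\pi$ of tiles whose supports are pairwise
disjoint and cover $C$. A tiling $\pi'$ {\em refines} $\pi$ if each of its
tiles is a descendant of a tile of $\pi$. A {\em decorated tiling} $x$ consists
of a tiling $\pi(x)$ and a cluster $S^x_\tau$ in each $\tau\in\pi(x)$. We write
$x\leq y$ if $\pi(y)$ refines $\pi(x)$ and
\[ \rho_\sigma(S^x_\tau)\subset S^y_\sigma \]
whenever $\sigma\in\pi(y)$ is a descendant of $\tau\in\pi(x)$.
\end{definition}

\noindent
Decorated tilings form a poset $\PP$ on which $V$ acts. Let $\PP_k$ be the
invariant subposet of those with at most $k$ tiles.

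\begin{lemma}\label{directed}
The poset $\PP$ is contractible.
\end{lemma}

\begin{proof}
Call a tile {\em standard} if it is a descendant of the tile $\Gamma$ of the
identity chart. By the definition of a chart, all sufficiently deep descendants
of any tile are standard. Hence every tiling is refined by the tiling made of
all standard tiles of depth $\ell$, for all large $\ell$.

\pa
Given $x,y\in\PP$, choose a common refinement $\pi$ of $\pi(x)$ and $\pi(y)$.
For $\sigma\in\pi$ let $F_\sigma\subset\sigma$ be the union of the images under
$\rho_\sigma$ of the relevant cluster of $x$ and the relevant cluster of $y$.
This is a finite set. Replace each $\sigma$ by all its descendants $\sigma'$ of
a sufficiently large depth. The sets $\rho_{\sigma'}(F_\sigma)$ are then
clusters, and they define an upper bound for $x$ and $y$. We conclude by (P1).
\end{proof}

\begin{lemma}\label{cocompact}
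The action of $V$ on $\PP_k$ has finite stabilizers and finitely many orbits of
simplices.
\end{lemma}

\begin{proof}
Let $(\alpha^1,\ldots,\alpha^j)$ and $(\beta^1,\ldots,\beta^j)$ be tuples of
charts, each with images forming a partition of $C$. There is exactly one
$v\in V$ with $v\alpha^i=\beta^i$ for all $i$, namely the map equal to
$\beta^i(\alpha^i)^{-1}$ on $\alpha^i(C)$.

\pa
Given $x\in\PP_k$, choose a chart $\alpha^i$ in each of its clusters. The
cluster is then a subset of $\alpha^i\Nuc$. It follows that there are finitely
many orbits of elements of $\PP_k$. An element of $V$ which fixes $x$ is
determined by its action on the finite union of the clusters of $x$, so the
stabilizers are finite.

\pa
Finally, only finitely many elements of $\PP_k$ lie above a given $x$. Indeed,
$\pi(x)$ has finitely many refinements with at most $k$ tiles, and only
finitely many clusters contain a given chart. So there are finitely many orbits
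of chains.
\end{proof}

\subsection{Merging tiles}
Fix a decorated tiling $x$ with exactly $k$ tiles, where $k\geq d$, and put
\[ \QQ=\{y\in\PP_{k-1}\;;\;y\leq x\}. \]
A {\em merger} is a tile $\mu$ whose $d$ children all belong to $\pi(x)$. The
set of these children is the {\em block} of $\mu$. Let $E_\mu$ be the set of
clusters $S\subset\mu$ such that $\rho_\sigma(S)\subset S^x_\sigma$ for all
$\sigma$ in the block. It is ordered by inclusion, and it may be empty.

\begin{lemma}\label{exist}
Every set of $d$ tiles of $\pi(x)$ is the block of a merger $\mu$ with
$E_\mu\neq\emptyset$.
\end{lemma}

\begin{proof}
Index the tiles as $\sigma_a$, $a\in A$, and choose $\beta^a\in S^x_{\sigma_a}$.
These charts have disjoint images, so $\alpha(a\xi)=\beta^a(\xi)$ defines a
chart. The tile $\mu=\alpha\Gamma$ has the required block, and
$\{\alpha\}\in E_\mu$.
\end{proof}

\noindent
Let $M$ be a non-empty set of mergers with pairwise disjoint blocks, and choose
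$S_\mu\in E_\mu$ for each $\mu\in M$. In $x$, replace the block of each
$\mu\in M$ by the tile $\mu$ with the cluster $S_\mu$, and keep all other tiles
with their clusters. This gives an element $(M,S)$ of $\QQ$. Let
$\QQ'\subset\QQ$ be the set of elements of this form. Its order is given by
\begin{equation}\label{order}
(M,S)\leq(M',S')\iff M'\subset M\text{ and }S_\mu\subset S'_\mu
\text{ for all }\mu\in M'.
\end{equation}

\begin{lemma}\label{elementary}
The inclusion $\QQ'\subset\QQ$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
For $y\in\QQ$ let $M(y)$ be the set of mergers which are descendants of tiles of
$\pi(y)$. The refinement from $\pi(y)$ to $\pi(x)$ is described by a finite
$d$-ary forest with roots $\pi(y)$ and leaves $\pi(x)$, and $M(y)$ is the set of
vertices of this forest having $d$ leaves as children. The refinement is proper,
so $M(y)$ is non-empty. The blocks of its elements are pairwise disjoint.

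\pa
If $\mu\in M(y)$ is a descendant of $\tau\in\pi(y)$, put
$S_\mu=\rho_\mu(S^y_\tau)$. Since $y\leq x$, we have $S_\mu\in E_\mu$. Thus
$r(y)=(M(y),S)$ belongs to $\QQ'$. Moreover $y\leq r(y)$: the required inclusion
is an equality at the tiles of $M(y)$, and at the other tiles it is part of the
relation $y\leq x$. If $y\in\QQ'$, then $r(y)=y$.

\pa
Suppose that $y\leq y'$ in $\QQ$. Descendants of tiles of $\pi(y')$ are
descendants of tiles of $\pi(y)$, so $M(y')\subset M(y)$. Let $\mu\in M(y')$
descend from $\tau'\in\pi(y')$, and let $\tau'$ descend from $\tau\in\pi(y)$.
Then
\[ \rho_\mu(S^y_\tau)=\rho_\mu(\rho_{\tau'}(S^y_\tau))
\subset\rho_\mu(S^{y'}_{\tau'}). \]
By (\ref{order}) we get $r(y)\leq r(y')$. The lemma follows from (P2).
\end{proof}

\noindent
Let $J$ be the flag complex whose vertices are the pairs $(\mu,S)$, with $\mu$ a
merger and $S\in E_\mu$. Two distinct vertices $(\mu,S)$ and $(\mu',S')$ are
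adjacent if the blocks of $\mu$ and $\mu'$ are disjoint, or if $\mu=\mu'$ and
one of $S,S'$ contains the other.

\begin{lemma}\label{flag}
The complex $J$ is homotopy equivalent to $\QQ'$.
\end{lemma}

\begin{proof}
A simplex of $J$ consists of a non-empty set $M$ of mergers with pairwise
disjoint blocks, together with a non-empty chain in $E_\mu$ for each
$\mu\in M$. Send it to $(M,S)$, where $S_\mu$ is the smallest member of the
chain. Enlarging the simplex can only enlarge $M$ and shrink these smallest
members. By (\ref{order}) we obtain an order-preserving map $h$ from the poset
of simplices of $J$ to the opposite poset of $\QQ'$.

\pa
The fiber of $h$ over $(M,S)$, in the sense of (P3), consists of the simplices
all of whose vertices $(\mu,S')$ satisfy $\mu\in M$ and $S'\supset S_\mu$. They
form a cone with apex $(\mu,S_\mu)$, for any $\mu\in M$. So $h$ is a homotopy
equivalence.
\end{proof}

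\begin{proposition}\label{link}
If $\lfloor k/d\rfloor>d(n+2)$, then $\QQ$ is $n$-connected.
\end{proposition}

\begin{proof}
By the two previous lemmas it suffices to prove this for $J$. Choose
$\lfloor k/d\rfloor$ pairwise disjoint subsets of $\pi(x)$ with $d$ elements
each. By Lemma \ref{exist} they are the blocks of the vertices of a simplex
$\Delta$ of $J$. The block of any vertex of $J$ meets at most $d$ of them. Hence,
for any simplex of $J$ with at most $n+2$ vertices, some vertex of $\Delta$ is
adjacent to all its vertices. As $J$ is a flag complex, the union $U$ of the
closed stars of the vertices of $\Delta$ contains the $(n+1)$-skeleton of $J$.

\pa
Again because $J$ is flag, the intersection of any non-empty family of these
stars is the closed star of a face of $\Delta$, and so it is contractible. By
the nerve theorem $U$ is contractible. Therefore $J$ is $n$-connected.
\end{proof}

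\subsection{End of the proof of Theorem \ref{main3}}
Fix $n\geq2$, and choose $k_0$ with $\lfloor k_0/d\rfloor>d(n+2)$. For $k>k_0$
consider the inclusion $\PP_{k-1}\to\PP_k$. Its fiber over an element of
$\PP_{k-1}$ has a largest element, so it is contractible. Its fiber over an
element with exactly $k$ tiles is $n$-connected by Proposition \ref{link}. By
(P3) the inclusion induces a bijection on components and isomorphisms on
$\pi_i$ for $1\leq i\leq n$.

\pa
The union of the $\PP_k$ is contractible by Lemma \ref{directed}. Hence
$\PP_{k_0}$ is $n$-connected. Lemmas \ref{cocompact} and \ref{borel} show that
$V$ is of type $F_n$. Since $n$ was arbitrary, $V$ is of type $F_\infty$. \qed

\end{document}
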